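\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^d}
\newcommand{\one}{\mathbf 1}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Critical regularity of the flux]
{The critical regularity of the flux for genuinely nonlinear scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a genuinely nonlinear multidimensional scalar conservation law
is well posed even when its flux has less than one derivative in time and
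space. The coefficients may be sums of $BV$ and $C^\beta$ functions, with no
geometric restriction on the jump set, provided that the divergence of the
flux is integrable away from the jumps. If $\theta$ is the exponent of
nonlinearity and $\beta^2+\theta\beta>1$, the entropy solution exists, is
unique and $L^1$-stable, and is the limit of the whole vanishing viscosity
family. The threshold is sharp: for $d\ge3$, $\theta<1/(d+3)$ and
$\beta^2+\theta\beta<1$, we construct a $C^\beta$ flux for which bounded
Kruzhkov entropy solutions are not unique.
\end{abstract}

\maketitle

The subject of this paper is the Cauchy problem
\begin{equation}\label{cp}
\begin{cases}
\pa_tu+\Div_xf(t,x,u)=0, & z=(t,x)\in\Pi=(0,\infty)\times\R^d,\\
u|_{t=0}=u_0(x)\in[0,1], & x\in\R^d,
\end{cases}
\end{equation}
where $d\ge2$. The flux $f:\R^{d+1}\times[0,1]\to\R^d$ may be discontinuous
in $z$. To have the maximum principle, we assume throughout that
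$f(\cdot,0)=0$ and $\Div_xf(\cdot,1)=0$.

In models of porous media, sedimentation and traffic, the dependence on $z$
describes the medium, and there is no reason for it to be smooth. The basic
question is how rough it can be before Kruzhkov's theory \cite{Kru} breaks
down.

Much is known for a single interface in one dimension. Uniqueness was proved
in \cite{KRT} under a crossing condition. Mitrovi\'c \cite{Mit} removed that
condition, together with genuine nonlinearity, by transforming the unknown.
The $L^1$-contractive interface conditions were classified in \cite{AKR},
and the one selected by vanishing viscosity is described in \cite{Die,AM}.
Regulated coefficients in one dimension are treated in \cite{BGS}.

In several dimensions, there is a wide gap between existence and uniqueness.
Panov \cite{Pan10} obtained entropy solutions assuming essentially only that
the flux is genuinely nonlinear and that $\Div_xf$ is a measure. Uniqueness,
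on the other hand, is known for piecewise regular fluxes \cite{AM,Mit26}, and
for fluxes of class $SBV$ in $z$ \cite{CDD,CDDG}. The recent paper
\cite{Mit26} needs no nonlinearity, but takes the flux to be $C^2$ between
$C^2$ interfaces. In \cite{CDDG}, existence within the uniqueness class is
left open. Apart from fluxes whose roughness can be removed by a change of
the unknown \cite{Pan09}, all the uniqueness results we know require one full
derivative of the flux.

There is a good reason for this. For the linear flux $b(z)u$ with
$\Div_xb=0$, one derivative suffices \cite{DL,Amb}, while uniqueness and
selection by viscosity fail for $b\in C^\beta$, for every $\beta<1$
\cite{CCS}. We shall show that nonlinearity lowers this barrier, and we shall
determine by how much.

Put $a=\pa_\xi f(z,\xi)$, $F=(\xi,f)$ and $A=(1,a)$. We assume that there are
constants $L\ge1$, $\beta\in(0,1)$, $\theta\in(0,1/d]$, and a vector valued
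function $k\in BV_{loc}(\R^{d+1})$ with jump set $J$, such that the following
conditions hold for $z,z'$ outside a null set.

\smallskip
(F.1) $a(z,\cdot)\in W^{2,\infty}(0,1)$ and
$|a|+|\pa_\xi a|+|\pa_\xi^2a|\le L$.

(F.2) $|a(z,\xi)-a(z',\xi)|\le L|z-z'|^\beta+|k(z)-k(z')|$.

(F.3) For a.e.\ $\xi$, the distribution $\Div_xa(\cdot,\xi)$ is the sum of a
Radon measure concentrated on $J$ and a function $h(\cdot,\xi)$, where
$h\in L^1_{loc}(\R^{d+1}\times[0,1])$.

(F.4) $|\{\xi\in[0,1]:|A(z,\xi)\cdot\zeta|\le\delta\}|\le L\delta^\theta$ for
all $\delta>0$ and all unit vectors $\zeta\in\R^{d+1}$.
\smallskip

Condition (F.4) is the genuine nonlinearity condition of Lions, Perthame and
Tadmor \cite{LPT}. By Taylor's formula, a flux which is smooth in $\xi$
cannot satisfy it with $\theta>1/d$.

We use standard properties of $BV$ functions \cite{AFP} and the next two
theorems. By the strong traces $V^\pm(z)$ of a function $V$ on a hypersurface
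with normal $\nu$ we mean values such that the mean of $|V-V^\pm(z)|$ over
$\{y\in B_r(z):\pm(y-z)\cdot\nu>0\}$ tends to zero as $r\to0$.

\begin{theorem}\cite{ACM}\label{normal}
Let $V$ be a bounded vector field on an open subset of $\R^{d+1}$ whose
divergence is a Radon measure. Let $\Sigma=\{S=0\}$, where $S\in C^1$ and
$\nabla S\ne0$, and let $\nu=\nabla S/|\nabla S|$. Then there are
$\gamma^\pm\in L^\infty(\Sigma)$ such that
\[
\Div(\one_{\pm S>0}V)=\one_{\pm S>0}\Div V\pm\gamma^\pm\HH\res\Sigma .
\]
If $V$ has strong traces, then
$(\Div V)\res\Sigma=(V^+-V^-)\cdot\nu\,\HH\res\Sigma$.
\end{theorem}

\begin{theorem}\cite{MZ}\label{mz}
Let $\mu\ge0$ be an absolutely continuous measure on $\R^{d+1}$ such that
$\mu(B_R(y))\le\Xi R^d$ for all $y$ and $R$. Then
$\int|\phi|\,d\mu\le C_d\,\Xi\,|D\phi|(\R^{d+1})$ for every compactly
supported $\phi\in BV$.
\end{theorem}

By (F.2), the function $z\mapsto a(z,\cdot)\in C[0,1]$ has strong traces
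wherever $k$ has them. These traces inherit (F.1), (F.2) and (F.4). By (F.3)
and Theorem \ref{normal},
\[
\Div_xf(\cdot,\xi)=g(\cdot,\xi)\,\sigma,\qquad \sigma=dz+\HH\res J,
\]
where $g=\int_0^\xi h\,d\xi'$ off $J$, and $g=(F^+-F^-)\cdot\nu$ on $J$. The
Radon measure
\[
\Lambda=|Dk|+\|h(z,\cdot)\|_{L^1(0,1)}\,dz
\]
dominates both $\max_\xi|g|\,\sigma$ and
$\int_0^1|\Div_xa(\cdot,\xi)|\,d\xi$.

Our admissibility condition is the one from \cite{AM,CDD}. No regularity of
the solution is assumed. When $J=\emptyset$, it is Kruzhkov's condition.

\begin{definition}\label{adm}
A measurable function $u:\Pi\to[0,1]$ is an entropy solution to \eqref{cp} if

(D.1) $u(t,\cdot)\to u_0$ in $L^1_{loc}(\R^d)$ as $t\to0$ outside a null set;

(D.2) there is a Borel function $p:\Pi\to[0,1]$, equal to $u$ Lebesgue almost
everywhere, such that for every convex $\eta\in C^2[0,1]$
\begin{equation}\label{ent}
\Div_z\int_0^u\eta'(\xi)A(z,\xi)\,d\xi
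+\Big(\int_0^p\eta''(\xi)g(z,\xi)\,d\xi\Big)\sigma\le0
\quad\text{in }\mathcal D'(\Pi).
\end{equation}
\end{definition}

The critical exponent is the positive root of $\beta^2+\theta\beta=1$,
\[
\beta_c=\frac{\sqrt{\theta^2+4}-\theta}{2}<1 .
\]
For $\beta>\beta_c$, problem \eqref{cp} is well posed, and its solution is
the limit of the solutions to
\begin{equation}\label{vv}
\pa_tu^\eps+\Div_xf(z,u^\eps)=\eps\Delta_xu^\eps,\qquad u^\eps|_{t=0}=u_0
\end{equation}
(Theorem \ref{main}). For $\beta<\beta_c$, entropy solutions still exist, but
uniqueness can fail even if $k=0$ (Theorem \ref{counter}). The counterexample
requires $d\ge3$ and $\theta<1/(d+3)$. We do not decide sharpness for the
remaining pairs $(d,\theta)$, nor the case $\beta=\beta_c$.

\begin{remark}
Let $f=b(z)\xi+(\xi^2,\dots,\xi^{d+1})$, where $b\in BV_{loc}+C^\beta$ is
bounded and $\Div_xb=0$. Then $\theta=1/d$. In the plane, the problem is
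therefore well posed for $\beta>(\sqrt{17}-1)/4\approx0.781$. An example with
jumps of the normal flux is
$f=b(z)\xi+c(z)\xi(1-\xi)+(\xi^3,\dots,\xi^{d+2})$, where $c\in SBV_{loc}$ is
an arbitrary bounded field. Here $\theta=1/(d+1)$.
\end{remark}

Let us explain where $\beta_c$ comes from. If the kinetic equations of two
solutions are mollified at scale $r$, a commutator estimate of
Constantin--E--Titi type \cite{CET} gives an error of order $r^{\beta+s-1}$,
where $s$ is the $L^1$ regularity of the solutions. So we need $s>1-\beta$.
Regularity comes from velocity averaging \cite{LPT,TT}; see \cite{EKM} for
heterogeneous fluxes. On a region of size $T$, the velocity is known up to an
error $T^\beta$. Hence averaging acts at the scale $r=T^{1+\beta}$, and it
leaves an oscillation $T^{\theta\beta}$. This suggests
$s=\theta\beta/(1+\beta)$, which exceeds $1-\beta$ exactly when
$\beta>\beta_c$. The classical exponent $\theta/(2+\theta)$ of \cite{LPT} is
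smaller than $1-\beta_c$, so the averaging argument has to be refined.

Section 1 contains the regularity estimate and the existence of traces.
Well-posedness is proved in Section 2, and the counterexample is constructed
in Section 3.

\section{Regularity and traces of quasi-solutions}

In this section $\beta\in(0,1)$ is arbitrary. We write
$\chi=\chi_u(z,\xi)=\one_{\xi<u(z)}$, and we often use the identity
$\int_0^1|\chi(y,\xi)-\chi(z,\xi)|\,d\xi=|u(y)-u(z)|$.

\begin{definition}\label{quasi}
Let $\eps\ge0$ and let $\Omega\subset\R^{d+1}$ be open. A function
$u:\Omega\to[0,1]$, with $\nabla_xu\in L^2_{loc}$ if $\eps>0$, is an
$\eps$-quasi-solution if there is a signed Radon measure $M$ on
$\Omega\times[0,1]$ such that
\begin{equation}\label{kin}
\iint\chi\,(A\cdot\nabla_z\Theta+\eps\Delta_x\Theta)\,d\xi dz
=\int\pa_\xi\Theta\,dM,\qquad\Theta\in C_c^\infty(\Omega\times[0,1]).
\end{equation}
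We then put
$\lambda=\Lambda+|M|(\cdot\times[0,1])+\eps|\nabla_xu|^2dz$. If $\eps=0$, we
call $u$ a quasi-solution.
\end{definition}

Taking $\Theta$ independent of $\xi$, we see that $u$ solves the equation in
\eqref{vv}. The rescaling $u(z_0+R\,\cdot)$ with $R\le1$ preserves
(F.1)--(F.4) with the same $L$. It replaces $\eps$ by $\eps/R$ and $\lambda$
by $R^{-d}\lambda(z_0+R\,\cdot)$.

\begin{theorem}\label{reg}
Let $\beta'=\min\{\beta,\beta_c\}$ and $0\le s<\theta\beta'/(1+\beta')$. Let
$u$ be an $\eps$-quasi-solution in $\Omega$ with
$\eps+\lambda(\Omega)\le K$, and let $\Omega'\Subset\Omega$. Then
\begin{equation}\label{mod}
\int_{\Omega'}|u(z+y)-u(z)|\,dz\le C|y|^s,\qquad
|y|<\dist(\Omega',\pa\Omega),
\end{equation}
where $C$ depends only on $d,L,\beta,\theta,s,K,\Omega',\Omega$. In
particular, if $\beta\ge\beta_c$, then \eqref{mod} holds for every
$s<1-\beta_c$.
\end{theorem}

\begin{proof}
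Fix $0<\gamma<\beta'/(1+\beta')$. Then $\gamma<1/2$, and
\begin{equation}\label{expo}
\kappa:=\min\{\beta-\gamma(1+\beta),\ 1-2\gamma-\theta\gamma(1-\gamma)\}>0,
\qquad\gamma(1+\theta)<\tfrac23 .
\end{equation}
Indeed, the second entry of the minimum decreases in $\gamma$ and vanishes at
$\gamma=\beta_c/(1+\beta_c)$. At that point
$\gamma(1+\theta)=1-\beta_c^2/(1+\beta_c)$, which is less than $2/3$ because
$\theta\le1/2$ gives $\beta_c>0.78$.

The theorem is trivial for $s=0$. We assume it for some
$s\in[0,\theta\gamma)$, for all domains and all $K$, and prove it for
\[
s'=\min\{s+\kappa,\ (s+\theta\gamma)/2\}.
\]
Finitely many such steps reach any exponent below $\theta\gamma$.

\emph{Step 1. Reduction to one scale.}
Let $\rho_r$ be a standard mollifier supported in $B_r\subset\R^{d+1}$, and
put
\[
P_r=2\rho_r-\rho_r*\rho_r,\qquad\psi_r=\rho_r-\rho_{2r},\qquad
\tilde\psi_r=2\delta_0-\rho_r-\rho_{2r}.
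\]
Then $P_r-P_{2r}=\tilde\psi_r*\psi_r$, and both factors have zero mean. It is
enough to prove, for every $\Omega'\Subset\Omega$ and all small $r$, that
\begin{equation}\label{block}
\|\tilde\psi_r*\psi_r*u\|_{L^1(\Omega')}\le Cr^{s'}.
\end{equation}
To see this, let $r_j=2^{-j}r_0$ and
$u_j=(P_{r_j}+P_{2r_j})*\tilde\psi_{r_j}*\psi_{r_j}*u$. Then
$u=P_{r_0}*P_{r_0}*u+\sum_{j\ge1}u_j$, and \eqref{block} gives locally
$\|u_j\|_1+r_j\|\nabla u_j\|_1\le Cr_j^{s'}$. Since
$\sum_jr_j^{s'}\min\{1,|y|/r_j\}\le C|y|^{s'}$, estimate \eqref{mod} follows
with the exponent $s'$.

\emph{Step 2. The case $\eps\ge r^{2-2\theta\gamma}$.}
Locally, $\|\nabla_xu\|_1\le C\eps^{-1/2}$. Let $\bar u$ be the mollification
of $u$ in $x$ at the scale $R=r+\sqrt{r\eps}$. The equation and (F.2) give
\[
\|u-\bar u\|_1\le CR\eps^{-1/2},\qquad
\|\nabla_z\bar u\|_1\le C(R^{\beta-1}+\eps^{-1/2}+\eps^{1/2}/R).
\]
For $|y|\le2r$, the integral in \eqref{mod} is therefore at most
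$C(r\eps^{-1/2}+r^{1/2}+r^\beta)\le Cr^{\theta\gamma}$, which gives
\eqref{block}. From now on $\eps<r^{2-2\theta\gamma}$.

\emph{Step 3. Good balls.}
Put
\[
\delta=r^\gamma,\qquad T=r/\delta,\qquad\ell=\delta^{(1+\theta)/2},\qquad
\omega(y)=r^{-d-1}\int_{B_{2r}(y)}|u(y)-u(z)|\,dz .
\]
Cover $\Omega'$ by balls $B$ of radius $T$. Let $B'$ and $B^*$ be the
concentric balls of radii $(L+4)T$ and $(L+6)T$. We arrange that the balls
$3B^*$ have bounded overlap and lie in a fixed compact subset of $\Omega$. By
the inductive assumption,
\begin{equation}\label{ind}
\sum_B\int_{B^*}\omega\,dy\le Cr^s .
\end{equation}
Call $B$ good if $\lambda(3B^*)\le\delta^{-\theta}T^{d+1}$. The other balls
have total volume at most $C\delta^\theta\le Cr^{s'}$, so we may ignore them
in \eqref{block}.

For a good ball, we claim that
\begin{equation}\label{growth}
\int_{B^*\cap B_R(y)}\omega\le CT\delta^sR^d\qquad\text{for all }y\text{ and }R.
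\end{equation}
For $R\le T\delta^s$, this holds because $\omega\le C$. Let
$T\delta^s\le R\le T$, and let $B_R(y)$ meet $B^*$. By \eqref{expo} and
$sd<1/2$,
\[
R^{-d}\lambda(B_{2R}(y))\le T\delta^{-\theta-sd}
=r^{1-\gamma(1+\theta)-\gamma sd}\le1 .
\]
Also $\eps/R\le1$, and $r/R\le\delta^{1-s}$ is small. The inductive
assumption, applied to $u(y+R\,\cdot)$ in $B_2$, bounds the integral by
$CR^{d+1}(r/R)^s\le CT\delta^sR^d$. The case $R>T$ follows by covering $B^*$
with balls of radius $T$.

By the Poincar\'e inequality, we can choose $z_B\in2B^*$, outside the
exceptional null set, so that
$\int_{2B^*}|k-k(z_B)|\le CT|Dk|(2B^*)$. Apply Theorem \ref{mz} to a cut-off
of $k-k(z_B)$ supported in $2B^*$. In view of \eqref{growth}, we get
\begin{equation}\label{bvgain}
\int_{B^*}|k-k(z_B)|\,\omega\,dy\le CT\delta^s\lambda(2B^*).
\end{equation}

\emph{Step 4. The frozen equation.}
Let $A_0(\xi)=A(z_B,\xi)$. Convolving \eqref{kin} in $z$, we obtain
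$A_0\cdot\nabla(\psi_r*\chi)=\pa_\xi(\psi_r*M)+E$, where, omitting $\xi$,
\begin{align*}
E(z)={}&\int\big[\nabla\psi_r(z-y)\cdot(A_0-A(y))
+\eps\Delta_x\psi_r(z-y)\big](\chi(y)-\chi(z))\,dy\\
&-\chi(z)\,(\psi_r*\Div_xa)(z).
\end{align*}
In particular, $\psi_r*M$ is a Lipschitz function of $\xi\in(0,1)$. For
$0<\xi<1-\ell$, let $\langle\cdot\rangle$ denote the mean over the interval
of states $(\xi,\xi+\ell)$. Put $w=\langle\psi_r*\chi\rangle$ and
$\bar A=\langle A_0\rangle$. Then
\[
\bar A\cdot\nabla w=\frac1\ell\big[\psi_r*M\big]_\xi^{\xi+\ell}
+\langle E\rangle
+\Div_z\psi_r*\big(\bar A\langle\chi\rangle-\langle A_0\chi\rangle\big).
\]
The field $\bar A\langle\chi\rangle-\langle A_0\chi\rangle$ is bounded by
$L\ell$, and it vanishes unless $\xi<u<\xi+\ell$. So its $L^1$ norm in $\xi$
is at most $L\ell^2$. Using (F.2) and \eqref{bvgain}, we find
\begin{equation}\label{source}
\begin{split}
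\|\bar A\cdot\nabla w\|_{L^1(B'\times(0,1-\ell))}
\le{}&C\Big(\frac1\ell+\frac{T\delta^s}r\Big)\lambda(2B^*)\\
&+C\Big(\frac{T^\beta}r+\frac\eps{r^2}\Big)\int_{B^*}\omega
+C\frac{\ell^2}r|B| .
\end{split}
\end{equation}

\emph{Step 5. Averaging.}
We have $|\psi_r*u-\int_0^{1-\ell}w\,d\xi|\le C\ell\le C\delta^\theta$, and
\begin{equation}\label{duh}
w(z,\xi)=\int_0^1w(z-\tau T\bar A,\xi)\,d\tau
+T\int_0^1(1-\tau)(\bar A\cdot\nabla w)(z-\tau T\bar A,\xi)\,d\tau .
\end{equation}
Integrate \eqref{duh} in $\xi$, convolve with $\tilde\psi_r$, take the norm
in $L^1(B)$, and sum over the good balls. Only values in $B'$ are involved.
By \eqref{source} and \eqref{ind}, the second term contributes at most
\[
C\Big(\frac T\ell+\frac{T\ell^2}r\Big)
+C\Big(\frac{T^2\delta^s}r+\frac{T^{1+\beta}}r\,r^s+\frac{T\eps}{r^2}\,r^s\Big)
\le Cr^{\theta\gamma}+Cr^{s+\kappa}.
\]
Here we used \eqref{expo}, $s<\theta\gamma$, and
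$T\eps/r^2\le r^{1-2\gamma}$.

In the first term of \eqref{duh}, replace $w$ by $w\one_{B'}$. The mean in
$\tau$ is a Fourier multiplier $e(\zeta,\xi)$ with
$|e|\le\min\{1,2/|T\bar A\cdot\zeta|\}$. By (F.1),
$|\bar A(\xi)-A_0(\xi+\ell/2)|\le L\ell^2\le L\delta$. Hence (F.4) gives
\[
\int_0^{1-\ell}|e|^2d\xi
\le\int_0^1\big|\{\xi:|T\bar A\cdot\zeta|\le2\tau^{-1/2}\}\big|\,d\tau
\le C(T|\zeta|)^{-\theta}+C\delta^\theta .
\]
The squared modulus of the Fourier transform of $\tilde\psi_r$ is at most
$C\min\{1,(r|\zeta|)^\theta\}$. The product of these two bounds is at most
$C\delta^\theta$. Moreover, $\iint_{B'}w^2\le C\int_{B^*}\omega$, since
$|w|\le1$. By the Plancherel identity and the Cauchy--Schwarz inequality, the
first term contributes at most
\[
C\sum_B\Big(|B|\,\delta^\theta\int_{B^*}\omega\Big)^{1/2}
\le Cr^{(s+\theta\gamma)/2}.
\]
This proves \eqref{block}.
\end{proof}

Traces are now obtained by Vasseur's blow-up method \cite{Vas}; compare
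\cite{CDDG}.

\begin{lemma}\label{traces}
A quasi-solution $u$ has strong traces at $\HH$-a.e.\ point of every $C^1$
hypersurface. Moreover, $|Dk|$-a.e.\ point outside $J$ is a Lebesgue point of
$u$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{S=0\}$. For $\phi\in C^1[0,1]$, the field
$V_\phi=\int\phi A\chi\,d\xi$ satisfies $|\Div V_\phi|\le C_\phi\lambda$. Let
$\gamma_\phi^\pm$ be given by Theorem \ref{normal}. At $\HH$-a.e.\
$z_0\in\Sigma$, the traces $k^\pm(z_0)$ exist, we have
\begin{equation}\label{dens}
\lambda(B_r(z_0))=O(r^d),\qquad\lambda(B_r(z_0)\setminus\Sigma)=o(r^d),
\end{equation}
and $z_0$ is a Lebesgue point of $\gamma^\pm_\phi$ for every polynomial
$\phi$. Fix such a point, and let $\nu=\nu(z_0)$.

By Theorem \ref{reg}, the family $u(z_0+r\,\cdot)$ is precompact in
$L^1_{loc}$ as $r\to0$. Any limit $U(y)$ satisfies
\[
\Div\Big(\one_{y\cdot\nu>0}\int\phi A^+(z_0,\xi)\chi_U\,d\xi\Big)
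=\gamma^+_\phi(z_0)\,\HH\res\nu^\perp .
\]
This shows that $\gamma^+_\phi(z_0)=\int\phi\,\bar\gamma\,d\xi$ for some
$\bar\gamma\in L^\infty(0,1)$, which does not depend on $U$. By (F.4),
$A^+\cdot\nu\ne0$ for a.e.\ $\xi$. For a.e.\ $\xi$, the function
$\one_{y\cdot\nu>0}(\chi_U-\bar\gamma/(A^+\cdot\nu))$ is therefore constant
along lines transversal to $\nu^\perp$. Since it vanishes for $y\cdot\nu<0$,
it vanishes everywhere. Thus
$U=\int\bar\gamma/(A^+\cdot\nu)\,d\xi=:u^+$ for $y\cdot\nu>0$, for every
limit $U$. The other side is treated in the same way.

If $\lambda(B_r(z_0))=o(r^d)$, then $A^+=A^-$ and
$A^+\cdot\nabla\chi_U=0$ in the whole space, so that $u^+=u^-$. The set $Z$
where $\limsup r^{-d}\lambda(B_r)>0$ is $\sigma$-finite for $\HH$, and hence
$|Dk|(Z\setminus J)=0$. We have shown that the non-Lebesgue points of $u$
outside $Z$ meet every rectifiable hypersurface in an $\HH$-null set. By the
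coarea formula for the components of $k$, they form a $|Dk|$-null set.
\end{proof}

\section{Well-posedness above the threshold}

Our aim here is the following result.

\begin{theorem}\label{main}
Assume {\rm(F.1)--(F.4)} with $\beta^2+\theta\beta>1$. For every measurable
$u_0:\R^d\to[0,1]$, problem \eqref{cp} has a unique entropy solution $u$. The
solutions to \eqref{vv} converge to $u$ in $L^1_{loc}(\overline\Pi)$ as
$\eps\to0$. Any two entropy solutions satisfy, for all $R>0$ and a.e.\ $t>0$,
\begin{equation}\label{contr}
\int_{|x|<R}(u-v)_+(t,x)\,dx\le\int_{|x|<R+Lt}(u_0-v_0)_+\,dx .
\end{equation}
\end{theorem}

We need several lemmas. Among them, only Lemma \ref{kato} uses the assumption
$\beta>\beta_c$.

\begin{lemma}\label{semi}
An entropy solution is a quasi-solution, and for every $\xi\in[0,1]$
\begin{equation}\label{half}
\begin{split}
\Div_z\int_\xi^1A\chi\,d\xi'&\le-\one_{p>\xi}\,g(\cdot,\xi)\sigma,\\
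\Div_z\int_0^\xi A(1-\chi)\,d\xi'&\le\one_{p<\xi}\,g(\cdot,\xi)\sigma .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{ent}, let $\eta'\to\one_{(\xi,1]}$ with $\eta''$ supported to the
right of $\xi$. This gives the first inequality. For the second, let
$\eta'\to-\one_{[0,\xi)}$ with $\eta''$ supported to the left of $\xi$, and
add $\Div_zF(\cdot,\xi)=g\sigma$.

The distributions $M_\xi=-\Div_z\int_\xi^1A\chi\,d\xi'$ are divergences of
uniformly bounded fields, and $M_\xi\ge-\Lambda$. So they are measures with
locally uniformly bounded variation. The choice $\eta=\pm\xi$ gives $M_0=0$.
Integration by parts in $\xi$ now yields \eqref{kin} with $M=M_\xi\,d\xi$.
\end{proof}

At a point $z\in J$, denote the normal fluxes by
$\Phi^\pm(\xi)=F^\pm(z,\xi)\cdot\nu$. By Lemma \ref{traces} and Theorem
\ref{normal}, a quasi-solution satisfies the Rankine--Hugoniot condition
\[
\Phi^-(u^-)=\Phi^+(u^+)=:q_u\qquad\HH\text{-a.e.\ on }J\cap\Pi.
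\]
The next lemma identifies \eqref{ent} on $J$ with Diehl's condition
\cite{Die}, as in \cite{AM,CDD}.

\begin{lemma}\label{gamma}
Let $u$ be a quasi-solution in $\Pi$, and orient $\nu$ so that $u^-\le u^+$.
The restriction of \eqref{ent} to $J$ holds for some Borel function $p$ and
all convex $\eta$ if and only if, at $\HH$-a.e.\ point of $J\cap\Pi$, there
is $p\in[u^-,u^+]$ such that
\begin{equation}\label{G}
\Phi^-\ge q_u\ \text{ on }[u^-,p],\qquad\Phi^+\ge q_u\ \text{ on }[p,u^+].
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{normal} and integration by parts, the left-hand side of
\eqref{ent} has on $J$ the density
\[
\int_{u^-}^p\eta''(q_u-\Phi^-)\,d\xi+\int_p^{u^+}\eta''(q_u-\Phi^+)\,d\xi .
\]
Taking a countable dense family of $\eta''\ge0$ supported in $(u^-,u^+)$, we
obtain \eqref{G} for the projection of $p$ onto $[u^-,u^+]$. Conversely,
\eqref{G} makes the density nonpositive. A Borel choice is the largest
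$p\le u^+$ for which the first condition in \eqref{G} holds.
\end{proof}

\begin{lemma}\label{kato}
If $\beta>\beta_c$, any two entropy solutions satisfy the Kato inequality
\begin{equation}\label{K}
\Div_zV\le0\ \text{ in }\mathcal D'(\Pi),\qquad
V=\one_{u>v}\big(F(z,u)-F(z,v)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\chi=\one_{\xi<u}$ and $\bar\chi=\one_{\xi>v}$. The subscript $r$
denotes convolution with $\rho_r$. The fields
\[
V^r=\int_0^1\big[(A\chi)_r\bar\chi_r+(A\bar\chi)_r\chi_r
-A_r\chi_r\bar\chi_r\big]d\xi
\]
converge to $V$ in $L^1_{loc}$, and $\Div V^r=I^r+C^r$, where
\begin{align*}
I^r&=\int_0^1\big[\bar\chi_r\Div(A\chi)_r+\chi_r\Div(A\bar\chi)_r
-\chi_r\bar\chi_r\Div A_r\big]d\xi,\\
C^r&=\int_0^1\big[((A\chi)_r-A_r\chi_r)\cdot\nabla\bar\chi_r
+((A\bar\chi)_r-A_r\bar\chi_r)\cdot\nabla\chi_r\big]d\xi .
\end{align*}

In $I^r$, write out the factors $\chi_r$ and $\bar\chi_r$ as integrals in $y$
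and $y'$. Use the first inequality in \eqref{half} for $u$ with $\xi=v(y')$,
and the second for $v$ with $\xi=u(y)$. The part of $\sigma$ carried by $J$
contributes at most $3(\Lambda\res J)_r$. The Lebesgue part contributes the
integral of
\[
\one_{u(y)>v(y')}\big[g(y',u(y))-g(y'',u(y))+g(y'',v(y'))-g(y,v(y'))\big]
\]
against $\rho_r(z-y)\rho_r(z-y')\rho_r(z-y'')\,dy\,dy'dy''$. This tends to
zero in $L^1_{loc}$, because translations are continuous in
$L^1_{loc}(\R^{d+1};C[0,1])$.

Let $\omega_r(z)$ be the mean of $|u(y)-u(y')|+|v(y)-v(y')|$ over
$y,y'\in B_r(z)$. Then
$\int(|\nabla\chi_r|+|\nabla\bar\chi_r|)\,d\xi\le C\omega_r/r$. By (F.2) and
the Poincar\'e inequality, both commutators in $C^r$ are bounded by
$Cr^\beta+Cr^{-d}|Dk|(B_r(z))$. For $0\le\varphi\in C_c(\Pi)$, it follows
that
\[
\int\varphi|C^r|\,dz\le Cr^{\beta-1}\int\varphi\,\omega_r\,dz
+C\int\omega_{2r}(y)\sup_{B_r(y)}\varphi\ d|Dk|(y).
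\]
Theorem \ref{reg}, with $1-\beta<s<1-\beta_c$, shows that the first term
tends to zero. By Lemma \ref{traces}, the upper limit of the second is at
most $C\int_J\varphi\,d|Dk|$. Hence $\Div V\le C\Lambda\res J$.

So $\Div V$ is a measure which is nonpositive off $J$. On $J$, its density is
\[
(\one_{u^+>v^+}-\one_{u^->v^-})(q_u-q_v).
\]
Suppose that this is positive at a point where both solutions satisfy the
condition of Lemma \ref{gamma}. Reversing $\nu$ if necessary, we have
$q_u>q_v$, $u^+>v^+$ and $u^-<v^-$. Take $q\in(q_v,q_u)$. By continuity,
there are $\xi\in(u^-,v^-)$ and $\xi'\in(v^+,u^+)$ with
$\Phi^-(\xi)=\Phi^+(\xi')=q$. If $\xi\le\xi'$, then
$u^-<\xi\le\xi'<u^+$. Since $\xi\le p$ or $\xi'\ge p$, condition \eqref{G}
gives $q\ge q_u$. If $\xi'<\xi$, then $v^+<\xi'<\xi<v^-$, and \eqref{G} for
$v$, with $\nu$ reversed, gives $q\le q_v$. Both cases are impossible.
\end{proof}

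We turn to existence, and first recall the standard facts about \eqref{vv}.
Extend $f$ continuously, as a constant in $\xi$ on each side of $[0,1]$. The
Duhamel formula and the contraction principle give a unique bounded solution.
It is continuous in $\Pi$, belongs to $C([0,\infty);L^2_{loc})$, and has
$\nabla_xu^\eps\in L^2_{loc}$. Since $f$ is Lipschitz in $\xi$, testing the
difference of two equations with approximations of $\one_{u^\eps>v^\eps}$
gives
\begin{equation}\label{Kv}
\Div_z\big[\one_{u^\eps>v^\eps}(F(z,u^\eps)-F(z,v^\eps))\big]
\le\eps\Delta_x(u^\eps-v^\eps)_+ .
\end{equation}
With an exponentially decaying weight, this yields the comparison principle.
The constants $0$ and $1$ are solutions, so $0\le u^\eps\le1$.

\begin{lemma}\label{visc}
Let $\chi^\eps=\chi_{u^\eps}$. For $\Theta\in C^1_c(\Pi\times[0,1])$,
\begin{equation}\label{kv}
\begin{split}
\iint\chi^\eps A\cdot\nabla_z\Theta\,d\xi dz
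={}&\eps\int\nabla_xu^\eps\cdot\nabla_x[\Theta(z,u^\eps)]\,dz\\
&+\iint\chi^\eps g\,\pa_\xi\Theta\,d\xi d\sigma .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By density, it suffices to take $\Theta=\varphi(z)\eta'(\xi)$ with smooth
$\varphi$ and $\eta$. We have
\[
\int\varphi\,\eta''(u^\eps)f(z,u^\eps)\cdot\nabla_xu^\eps dz
=-\iint\chi^\eps\eta''f\cdot\nabla_x\varphi\,d\xi dz
-\iint\chi^\eps\eta''g\,\varphi\,d\xi d\sigma .
\]
If $f$ is mollified in $z$, this is the chain rule. The mollification can be
removed because $u^\eps$ is continuous. Now test \eqref{vv} with
$\varphi\eta'(u^\eps)$, insert this identity, and use
$\eta'(u)f(z,u)-\int_0^u\eta''f\,d\xi=\int_0^u\eta'a\,d\xi$.
\end{proof}

\begin{theorem}\label{exist}
Assume {\rm(F.1)--(F.4)} with any $\beta\in(0,1)$. The family
$(u^\eps)_{0<\eps\le1}$ is precompact in $L^1_{loc}(\overline\Pi)$, and each
of its limits as $\eps\to0$ is an entropy solution to \eqref{cp}.
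\end{theorem}

\begin{proof}
\emph{Step 1. The limit.}
Taking $\Theta=\xi\varphi(z)$ in \eqref{kv}, we see that
$\eps|\nabla_xu^\eps|^2$ is bounded in $L^1_{loc}(\Pi)$. Identity \eqref{kv}
is \eqref{kin} with
$M=\eps|\nabla_xu^\eps|^2\delta_{u^\eps}(d\xi)\,dz+\chi^\eps g\,d\xi d\sigma$.
So $u^\eps$ are $\eps$-quasi-solutions with locally uniformly bounded
$\lambda$, and Theorem \ref{reg} gives precompactness. Let $u$ be a limit
along a sequence $\eps\to0$. It is a quasi-solution.

For $0\le\phi\in C_c^\infty(\R^d)$, the equation and \eqref{kv} give,
uniformly in $\eps$,
\begin{gather*}
\Big|\int\phi\,(u^\eps(t)-u_0)\,dx\Big|\le C_\phi t,\\
\int\phi\,(u^\eps(t)^2-u_0^2)\,dx
\le C_\phi\big(t+\Lambda((0,t]\times\operatorname{supp}\phi)\big).
\end{gather*}
Both bounds pass to $u$ for a.e.\ $t$, and together they imply (D.1).

With $\Theta=\varphi\eta'$, identity \eqref{kv} shows that the left-hand side
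of \eqref{ent} is at most $C_\eta\Lambda\res J$. Hence \eqref{ent} holds off
$J$, and it remains to prove \eqref{G}. As in \cite{AKR,AM}, we compare
$u^\eps$ with a standing wave. In our setting the wave is only an approximate
solution.

\emph{Step 2. The standing wave.}
Let $\Sigma=\{S=0\}$ be one of countably many $C^1$ hypersurfaces which cover
$\HH$-almost all of $J\cap\Pi$. Take $z_0\in\Sigma\cap J$ at which the traces
exist, the Rankine--Hugoniot condition and \eqref{dens} hold, and which is a
Lebesgue point of $k^\pm$ on $\Sigma$. Normalize
$\nabla S(z_0)=\nu=(\nu_t,\nu_x)$. Below, $\Phi^\pm$, $u^\pm$ and $q_u$ are
taken at $z_0$, and we may assume that $u^-<u^+$. Then $\nu_x\ne0$, since
otherwise $\Phi^\pm(\xi)=\nu_t\xi$ and $u^-=u^+$.

By the intermediate value theorem, there is $p\in[u^-,u^+]$ such that
\[
\min_{[u^-,p]}\Phi^-=\min_{[p,u^+]}\Phi^+=:q\le q_u .
\]
If $q=q_u$, then \eqref{G} holds. Suppose that $q<q_u$, and solve
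\begin{equation}\label{wave}
|\nu_x|^2W'(y)=\Phi^\pm(W(y))-q\ \text{ for }\pm y>0,\qquad W(0)=p .
\end{equation}
The function $W$ is nondecreasing. Its limits at $\pm\infty$ satisfy
$\Phi^\pm(W^\pm)=q$ and $u^-<W^-\le W^+<u^+$.

Put $W_\eps=W(S/\eps)$ and $e_\eps=\eps^{-1}W'(S/\eps)$, and write
$B_r=B_r(z_0)$. Use $S$ as a local coordinate. Since $\int W'\le1$, the trace
theorem in $BV$ gives, as $r\to0$,
\begin{equation}\label{layer}
\begin{gathered}
\limsup_{\eps\to0}\int_{B_r}e_\eps\,dz=O(r^d),\\
\limsup_{\eps\to0}\int_{B_r\cap\{\pm S>0\}}e_\eps|k-k^\pm(z_0)|\,dz=o(r^d).
\end{gathered}
\end{equation}

\emph{Step 3. Comparison.}
Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,0]$ and $H=1$ on
$[\kappa,\infty)$, where $0<\kappa<u^+-W^+$. Let
$\varphi=\varphi_0((z-z_0)/r)$, where $0\le\varphi_0\in C_c^\infty(B_1(0))$
and $\int_{\nu^\perp}\varphi_0\,d\HH=1$. We denote by $\mathcal E$ any
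quantity such that
\[
\limsup_{r\to0}\limsup_{\eps\to0}r^{-d}|\mathcal E|\le C\kappa,
\]
with $C$ independent of $\kappa$. Since $u$ has strong traces and $u^-<W^-$,
\begin{equation}\label{I}
\begin{split}
I:={}&\iint\chi^\eps H(\xi-W_\eps)A\cdot\nabla\varphi\,d\xi dz\\
={}&-r^d\int_0^{u^+}H(\xi-W^+)(\Phi^+)'\,d\xi+\mathcal E
=-r^d(q_u-q)+\mathcal E .
\end{split}
\end{equation}

On the other hand, we can take $\Theta=\varphi H(\xi-W_\eps)$ in \eqref{kv},
by mollifying the Lipschitz function $W_\eps$. Put $w=u^\eps-W_\eps$. For a
Lipschitz function $b(\xi)$,
\[
\Big|\int\chi^\eps H'(\xi-W_\eps)b\,d\xi-H(w)b(W_\eps)\Big|
\le\kappa\operatorname{Lip}b .
\]
By \eqref{layer} and (F.2), we may replace $A\cdot\nabla W_\eps$ by
$e_\eps(\Phi^\pm)'$ on $\{\pm S>0\}$, with an error $\mathcal E$. By the
choice of $z_0$, we may likewise replace $g\sigma$ by
$(\Phi^+-\Phi^-)\HH\res\Sigma$. The term containing
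$\eps\nabla_xu^\eps\cdot\nabla_x\varphi$ vanishes as $\eps\to0$. Therefore
\begin{equation}\label{I2}
I=\eps\int\varphi H'(w)\nabla_xu^\eps\cdot\nabla_xw\,dz
+\int\varphi H(w)\,d\mu_\eps+\mathcal E,
\end{equation}
where
$\mu_\eps=e_\eps(\Phi^\pm)'(W_\eps)\,dz+(\Phi^+-\Phi^-)(p)\,\HH\res\Sigma$.

By Young's inequality,
\begin{align*}
\eps\nabla_xu^\eps\cdot\nabla_xw
&=\eps|\nabla_xw|^2+W'(S/\eps)\nabla_xS\cdot\nabla_xw\\
&\ge W'(S/\eps)\,\nu_x\cdot\nabla_xw-Ce_\eps|\nabla S-\nu|^2 .
\end{align*}
The last term contributes $\mathcal E$ to \eqref{I2}, since $\nabla S$ is
continuous. By \eqref{wave}, the function $W'(S/\eps)$ is in $BV$, and
\[
|\nu_x|^2D_x[W'(S/\eps)]=e_\eps(\Phi^\pm)'(W_\eps)\nabla_xS\,dz
+(\Phi^+-\Phi^-)(p)\frac{\nabla_xS}{|\nabla S|}\HH\res\Sigma .
\]
It is bounded and tends to zero a.e. Since $H(w)$ is continuous, we can
integrate by parts, and we find
\[
\int\varphi\,W'(S/\eps)\,\nu_x\cdot\nabla_xH(w)\,dz
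=-\int\varphi H(w)\,d\mu_\eps+\mathcal E .
\]
So \eqref{I2} gives $I\ge\mathcal E$. Together with \eqref{I}, this implies
$q_u-q\le C\kappa$ for every small $\kappa$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence follows from Theorem \ref{exist}. The field in \eqref{K} has time
component $(u-v)_+$, and its space component is bounded by $L(u-v)_+$.
Testing \eqref{K} with approximations of the characteristic function of a
cone, as in \cite{Kru}, and using (D.1), we obtain \eqref{contr}. This gives
uniqueness. The precompact family $(u^\eps)$ thus has only one limit point as
$\eps\to0$, and so it converges.
\end{proof}

\section{Non-uniqueness below the threshold}

Finally, we show that $\beta_c$ cannot be lowered.

\begin{theorem}\label{counter}
Let $d\ge3$, $0<\theta<1/(d+3)$, $\beta>0$ and $\beta^2+\theta\beta<1$. There
exist a flux satisfying {\rm(F.1)--(F.4)} with $k=0$, and a continuous
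initial function, for which \eqref{cp} has two different Kruzhkov entropy
solutions with values in $[0,1]$.
\end{theorem}

We shall construct two entropy solutions which violate \eqref{K}. The
velocity has the form $a=a^1(t,\xi)+a^0(t,x,\xi)$. The field $a^1$ is
genuinely nonlinear at every time, but it oscillates so fast that it displaces
the level sets of the solutions very little. The field $a^0$ carries mass into
a Cantor set along two trees, and out of it along two others. Self-similar
flows through a Cantor set go back to Aizenman \cite{Aiz}.

Put $s=\theta\beta/(1+\beta)$ and fix $\beta_1\in(\beta,1-s)$; this interval
is nonempty by assumption. For a large integer $m$, let
\[
\tau=(d/m)^{1/\theta},\qquad\varrho=\tau^{1+1/\beta}=(d/m)^{1/s}.
\]
We fix $m$ first, and then a small number $\alpha>0$. Constants $c_d,C_d$
depend only on $d$. Constants $c,C$ may depend on $m$, but not on $\alpha$ or
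on the generation $j$.

Let $\mathcal I_0=\{[0,1]\}$. Divide each $I\in\mathcal I_j$ into $m$ equal
closed intervals $I_1,\dots,I_m$, alternating with $m+1$ equal gaps, so that
the gaps occupy the fraction $(j+2)^{-2}$ of $I$. These gaps are said to be
of generation $j$, and the intervals $I_i$ form $\mathcal I_{j+1}$. Then
$m^{-j}/2\le|I|\le m^{-j}$. With $I$ we associate two $C^{1,1}$ functions
which vanish outside $I$.

The function $Y_I$ equals $y_i=(i/m,(i/m)^2,\dots,(i/m)^d)$ on $I_i$. On each
gap of $I$, parametrized affinely by $\lambda\in[0,1]$, it is the cubic which
joins the end values with zero end slopes, plus
\begin{equation}\label{bump}
(1-\lambda)^2(\lambda^2,\lambda^3,\dots,\lambda^{d+1}).
\end{equation}
The function $\phi_I\ge0$ has integral one. It is cubic on the first and the
last gap of $I$, and constant between them. We have $|Y_I|\le C_d$ and
$\phi_I\le Cm^j$. Each of the first two derivatives costs a factor
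$Cm^j(j+2)^2$. Moreover,
\begin{equation}\label{refine}
\Big\|\phi_I-\frac1m\sum_{i=1}^m\phi_{I_i}\Big\|_{L^1}\le C(j+2)^{-2}.
\end{equation}

Let $R(t)$ be the product, over $i=1,\dots,d-1$, of the rotations by the
angle $2^it$ in the $(x_i,x_{i+1})$-plane. No nontrivial signed sum of these
frequencies vanishes. So the mean of $R$ is the product of the means of the
factors, which is zero. Define
\[
a^1(t,\xi)=\alpha\sum_{j\ge0}\tau^jR(\tau^{-j/\beta}t)
\sum_{I\in\mathcal I_j}Y_I(\xi),\qquad
D(t,\xi)=\int_0^ta^1(t',\xi)\,dt' .
\]
For large $m$ we have $\tau m^2<1$, so $a^1$ satisfies (F.1). As a lacunary
series, it is $C^\beta$ in $t$, uniformly in $\xi$.

\begin{lemma}\label{nondeg}
Let $b(\xi)$ be a linear combination, with arbitrary vector coefficients, of
at most $K$ of the functions $\phi_I$. Then, for all $t,c_0\in\R$, all unit
vectors $\omega\in\R^d$ and all $\delta>0$,
\[
|\{\xi:|\omega\cdot(a^1(t,\xi)+b(\xi))-c_0|\le\alpha\delta\}|
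\le C(K)\,\delta^\theta .
\]
\end{lemma}

\begin{proof}
Call this set $E$, and assume that $\delta\le1$. On a gap $G$ of generation
$j$, the function $\omega\cdot(a^1+b)-c_0$ is a polynomial of degree at most
$d+3$. The components of \eqref{bump} are linearly independent modulo cubics,
so its maximum modulus on $G$ is at least $c_d\alpha\tau^j$. The standard
sublevel estimate for polynomials gives
\begin{equation}\label{gap}
|E\cap G|\le C|G|\min\{1,(\delta\tau^{-j})^{1/(d+3)}\}.
\end{equation}
In particular, $|E\cap G|\le Cm^{-j}(\delta\tau^{-j})^\theta\le C\delta^\theta$.
Outside at most $2K$ gaps, $b$ takes at most $2^K$ values. Since $c_0$ is
arbitrary, it therefore suffices to treat $b=0$.

Let $\tau^{j_0+1}<\delta\le\tau^{j_0}$, and let $I\in\mathcal I_j$ with
$j<j_0$. If $E$ meets $I_i$, then $|\omega'\cdot y_i-c'|\le C_d\tau$, where
the unit vector $\omega'$ and the number $c'$ do not depend on $i$. If this
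happened for $d+1$ indices, Lagrange interpolation at the nodes $i/m$ would
give $1=|\omega'|\le C_d\tau m^d$, which is false for large $m$. Hence $E$
meets at most $d^j$ intervals of $\mathcal I_j$, for every $j\le j_0$. Using
\eqref{gap}, $d/m=\tau^\theta$ and $\theta<1/(d+3)$, we conclude that
\[
|E|\le\tau^{\theta j_0}+C\sum_{j<j_0}\tau^{\theta j}\tau^{(j_0-j)/(d+3)}
\le C\delta^\theta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
\emph{Step 1. Four trees.}
Let $B$ be the closed unit ball of $\R^d$. Let $P_1,\dots,P_4$ be the closed
balls of radius $1/8$ whose centers $n_1,\dots,n_4$ are $\pm e_1,\pm e_2$.
Choose a multiple $N\ge c_d\varrho^{-d}$ of $m$, and points
$x_1,\dots,x_N\in\frac12B$ at mutual distances at least $4\varrho$. Put
$S_lx=x_l+\varrho x$. There are pairwise disjoint compact sets
$O_1,\dots,O_4$ with connected interiors such that
\[
P_i\cup\bigcup_lS_lP_i\subset O_i\subset B\cup P_i,\qquad
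O_i\cap S_lB\subset S_lP_i .
\]
Indeed, join $P_i$ to each $S_lP_i$ by a polygonal arc in $B$ which avoids
all the other balls. Since $d\ge3$, the arcs can be taken disjoint. Then
thicken them slightly.

For a word $w=l_1\dots l_j$, put $S_w=S_{l_1}\circ\dots\circ S_{l_j}$ and
$O_{i,w}=S_wO_i$. For the empty word we add a half-cylinder:
$O_{i,\emptyset}=O_i\cup(P_i+[0,\infty)n_i)$. Let $I_\emptyset=[0,1]$, and
let $I_{wl}$ be the subinterval of $I_w$ whose index is congruent to $l$
modulo $m$.

If the longest common prefix of $w$ and $w'$ has length $j$, then
\begin{equation}\label{sep}
\dist(O_{i,w},O_{i',w'})\ge c\varrho^j,
\end{equation}
unless $i=i'$ and the words are equal or differ by one appended letter. To
see this, remove the common prefix. Words with different first letters give
subsets of disjoint balls $S_l(\frac98B)$. For $i\ne i'$, the set $O_i$ is
disjoint from $O_{i'}$ and from every $S_lO_{i'}$. Words of length at least
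two give subsets of the balls $S_l(\frac34B)$, which do not meet $O_i$.
Finally, each half-cylinder is at positive distance from $\frac34B$ and from
the other three sets $O_{i',\emptyset}$.

\emph{Step 2. The solutions.}
Let $\Psi$ be the absolutely continuous function with $\Psi(0)=0$ whose
derivative is $\varrho^j/|G|$ on each gap $G$ of generation $j$, and zero
elsewhere. The gaps are dense, so $\Psi$ is strictly increasing. Since
$m\varrho<1$ and the primitive of $R$ is bounded,
\begin{equation}\label{psi}
\osc_I\Psi\le C\varrho^j\quad(I\in\mathcal I_j),\qquad
|D(t,\xi)-D(t,\xi')|\le C\alpha|\Psi(\xi)-\Psi(\xi')| .
\end{equation}
Define $u_0$ by
\[
\Psi(u_0(x))=\sup_w\big(\Psi(\max I_w)-C_1\dist(x,O_{1,w}\cup O_{3,w})\big)_+ .
\]
The function $\Psi(u_0)$ is $C_1$-Lipschitz. For large $C_1$, \eqref{sep} and
\eqref{psi} give, for every $w$,
\begin{equation}\label{u0}
u_0\ge\max I_w\ \text{ on }O_{1,w}\cup O_{3,w},\qquad
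u_0\le\min I_w\ \text{ on }O_{2,w}\cup O_{4,w}.
\end{equation}
For small $\alpha$, the function $\xi\mapsto\Psi(\xi)-\Psi(u_0(x-D(t,\xi)))$
is strictly increasing, by \eqref{psi}. Let $u(t,x)\in[0,1]$ be its zero.
Then $u$ is continuous, $u(0,\cdot)=u_0$, and
\begin{equation}\label{free}
\chi_u(t,x,\xi)=\chi_{u_0}(x-D(t,\xi),\xi),\qquad
\pa_t\chi_u+\Div_x(a^1\chi_u)=0 .
\end{equation}
Define $v_0$ and $v$ in the same way, with the indices $3$ and $4$ exchanged.

\emph{Step 3. Flows along the trees.}
Let $\pi_i$ be a smooth probability density supported in the interior of
$P_i$. For a word $w$ of length $j$, put
$\pi_{i,w}=\varrho^{-jd}\pi_i\circ S_w^{-1}$ and $D_w(t)=D(t,\min I_w)$. Note
that $D_\emptyset=0$. The interior of $O_i$ is connected, so there is a
smooth field $X_{il}(x;0)$, compactly supported in it, with divergence
$\pi_{i,l}-\pi_i$. Put
\begin{align*}
X_{il}(x;y)&=X_{il}(x;0)-y\int_0^1\pi_{i,l}(x-\lambda y)\,d\lambda,\\
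X_i(x)&=n_i\int_0^\infty\pi_i(x-\lambda n_i)\,d\lambda .
\end{align*}
These fields have divergences $\pi_{i,l}(x-y)-\pi_i(x)$ and $\pi_i(x)$.
Define $b_i=\phi_{[0,1]}(\xi)X_i(x)+\sum_wb_{i,w}$, where
\[
b_{i,w}=\frac{\varrho^{-j(d-1)}}{N^{j+1}}\sum_{l=1}^N\phi_{I_{wl}}(\xi)\,
X_{il}\Big(S_w^{-1}(x-D_w);\frac{D_{wl}-D_w}{\varrho^j}\Big).
\]
We count the first term of $b_i$ among those with index $(i,\emptyset)$. For
small $\alpha$, \eqref{psi} shows that a term with index $(i,w)$ can be
nonzero at $(t,x,\xi)$ only if
\begin{equation}\label{supp}
\xi\in\operatorname{int}I_w\quad\text{and}\quad x-D(t,\xi)\in O_{i,w}.
\end{equation}
By \eqref{sep} and \eqref{psi}, at most two indices $(i,w)$ are then active
at any given $(t,x)$.

For large $m$,
\[
\frac m{N\varrho^{d-1}}\le\frac{m\varrho}{c_d}
=\frac d{c_d}\varrho^{1-s}\le\varrho^{\beta_1}.
\]
This is where we use $\beta<\beta_c$. It follows that
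$|b_{i,w}|\le C\varrho^{\beta_1j}$ and
$|\nabla_zb_{i,w}|\le C\varrho^{(\beta_1-1)j}$. So $b_i$ is $C^\beta$ in $z$,
uniformly in $\xi$. Since $2s<\beta$, we also have $\varrho^{\beta_1}m^2<1$
for large $m$, and $b_i$ satisfies (F.1).

The divergences of the partial sums telescope. In the sense of distributions,
\begin{equation}\label{divb}
\Div_xb_i=\mu+\sum_wh_{i,w},
\end{equation}
where
\begin{align*}
h_{i,w}&=N^{-j}\pi_{i,w}(x-D_w)\Big(\phi_{I_w}-\frac1N\sum_l\phi_{I_{wl}}\Big),\\
\mu&=\lim_{j\to\infty}N^{-j}\sum_{|w|=j}\pi_{i,w}(x-D_w)\,\phi_{I_w}.
\end{align*}
By \eqref{refine}, $\sum_w\iint|h_{i,w}|\,dxd\xi\le C$ for every $t$. Hence
the limit $\mu$ exists. For each $t$, it is a limit of probability densities
in $(x,\xi)$ supported in a fixed bounded set, so $\mu$ is a nonzero
nonnegative measure. It does not depend on $i$, because the four densities
$\pi_{i,w}$ are supported in one ball of radius $2\varrho^j$.

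Put $g_i=\sum_w\int_0^\xi h_{i,w}\,d\xi'$. Since $\int_0^1h_{i,w}\,d\xi=0$,
the terms of this series also satisfy \eqref{supp}, and $g_i$ vanishes at
$\xi=0$ and $\xi=1$.

\emph{Step 4. Conclusion.}
Let
\[
a^0=b_3+b_4-b_1-b_2,\qquad f(z,\xi)=\int_0^\xi(a^1+a^0)\,d\xi' .
\]
Conditions (F.1) and (F.2) hold with $k=0$. The measure $\mu$ cancels in
$\Div_xa^0$. So (F.3) holds with $g=g_3+g_4-g_1-g_2$, and
$\Div_xf(\cdot,1)=0$. If the space component of a unit vector $\zeta$ is
small, then $|A\cdot\zeta|\ge1/2$. For the other $\zeta$, condition (F.4)
follows from Lemma \ref{nondeg} with $K=2N+1$.

By \eqref{u0}, \eqref{free} and \eqref{supp}, we have $\chi_u=1$ wherever a
term with $i=1,3$ is nonzero, and $\chi_u=0$ wherever a term with $i=2,4$ is
nonzero. Thus $a^0\chi_u=b_3-b_1$ and $g\chi_u=g_3-g_1$. From \eqref{free}
and \eqref{divb},
\[
\Div_z(A\chi_u)=\pa_\xi(g\chi_u).
\]
Multiplying by $\eta'(\xi)$ and integrating over $[0,1]$, we obtain
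\eqref{ent} with equality. So $u$ is an entropy solution, and in the same way
so is $v$. However, $a^0\chi_u(1-\chi_v)=b_3$, and the product
$\chi_u(1-\chi_v)$ also solves the transport equation in \eqref{free}. Hence
the field $V=\int_0^1A\chi_u(1-\chi_v)\,d\xi$ from \eqref{K} satisfies
\[
\Div_zV=\mu(\cdot\times[0,1]).
\]
This measure is nonnegative and nonzero, so the pair $(u,v)$ violates
\eqref{K}.

By Theorem \ref{exist}, the solutions to \eqref{vv} with data $u_0$ and $v_0$
converge, along a common sequence $\eps\to0$, to entropy solutions $\tilde u$
and $\tilde v$. By \eqref{Kv}, this pair does satisfy \eqref{K}. Therefore
$\tilde u\ne u$ or $\tilde v\ne v$, and one of the functions $u_0$, $v_0$
gives rise to two different entropy solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman, \emph{On vector fields as generators of flows: a
counterexample to Nelson's conjecture}, Ann. of Math. 107 (1978).

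\bibitem{Amb} L.~Ambrosio, \emph{Transport equation and Cauchy problem for
$BV$ vector fields}, Invent. Math. 158 (2004).

\bibitem{ACM} L.~Ambrosio, G.~Crippa, S.~Maniglia, \emph{Traces and fine
properties of a $BD$ class of vector fields and applications}, Ann. Fac. Sci.
Toulouse Math. 14 (2005).

\bibitem{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of bounded
variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AKR} B.~Andreianov, K.~H.~Karlsen, N.~H.~Risebro, \emph{A theory of
$L^1$-dissipative solvers for scalar conservation laws with discontinuous
flux}, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{AM} B.~Andreianov, D.~Mitrovi\'c, \emph{Entropy conditions for
scalar conservation laws with discontinuous flux revisited}, Ann. Inst.
H.~Poincar\'e Anal. Non Lin\'eaire 32 (2015).

\bibitem{BGS} A.~Bressan, G.~Guerra, W.~Shen, \emph{Vanishing viscosity
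solutions for conservation laws with regulated flux}, J. Differential
Equations 266 (2019).

\bibitem{CCS} M.~Colombo, G.~Crippa, M.~Sorella, \emph{Anomalous dissipation
and lack of selection in the Obukhov--Corrsin theory of scalar turbulence},
Ann. PDE 9 (2023).

\bibitem{CET} P.~Constantin, W.~E, E.~S.~Titi, \emph{Onsager's conjecture on
the energy conservation for solutions of Euler's equation}, Comm. Math. Phys.
165 (1994).

\bibitem{CDD} G.~Crasta, V.~De Cicco, G.~De Philippis, \emph{Kinetic
formulation and uniqueness for scalar conservation laws with discontinuous
flux}, Comm. Partial Differential Equations 40 (2015).

\bibitem{CDDG} G.~Crasta, V.~De Cicco, G.~De Philippis, F.~Ghiraldin,
\emph{Structure of solutions of multidimensional conservation laws with
discontinuous flux and applications to uniqueness}, Arch. Ration. Mech. Anal.
221 (2016).

\bibitem{Die} S.~Diehl, \emph{A uniqueness condition for nonlinear
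convection-diffusion equations with discontinuous coefficients}, J.
Hyperbolic Differ. Equ. 6 (2009).

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, \emph{Ordinary differential
equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{EKM} M.~Erceg, K.~H.~Karlsen, D.~Mitrovi\'c, \emph{Regularity of
velocity averages in kinetic equations with heterogeneity}, arXiv:2507.04102.

\bibitem{KRT} K.~H.~Karlsen, N.~H.~Risebro, J.~D.~Towers, \emph{$L^1$
stability for entropy solutions of nonlinear degenerate parabolic
convection-diffusion equations with discontinuous coefficients}, Skr. K. Nor.
Vidensk. Selsk. (2003), no.~3.

\bibitem{Kru} S.~N.~Kruzhkov, \emph{First order quasilinear equations in
several independent variables}, Mat. Sb. 81 (1970).

\bibitem{LPT} P.-L.~Lions, B.~Perthame, E.~Tadmor, \emph{A kinetic
formulation of multidimensional scalar conservation laws and related
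equations}, J. Amer. Math. Soc. 7 (1994).

\bibitem{MZ} N.~G.~Meyers, W.~P.~Ziemer, \emph{Integral inequalities of
Poincar\'e and Wirtinger type for $BV$ functions}, Amer. J. Math. 99 (1977).

\bibitem{Mit} D.~Mitrovi\'c, \emph{New entropy conditions for scalar
conservation laws with discontinuous flux}, Discrete Contin. Dyn. Syst. 30
(2011).

\bibitem{Mit26} D.~Mitrovi\'c, \emph{Multidimensional scalar conservation
laws with discontinuous flux: well-posedness without non-degeneracy},
arXiv:2607.17310.

\bibitem{Pan09} E.~Yu.~Panov, \emph{On existence and uniqueness of entropy
solutions to the Cauchy problem for a conservation law with discontinuous
flux}, J. Hyperbolic Differ. Equ. 6 (2009).

\bibitem{Pan10} E.~Yu.~Panov, \emph{Existence and strong pre-compactness
properties for entropy solutions of a first-order quasilinear equation with
discontinuous flux}, Arch. Ration. Mech. Anal. 195 (2010).

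\bibitem{TT} E.~Tadmor, T.~Tao, \emph{Velocity averaging, kinetic
formulations, and regularizing effects in quasi-linear PDEs}, Comm. Pure
Appl. Math. 60 (2007).

\bibitem{Vas} A.~Vasseur, \emph{Strong traces for solutions of
multidimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 160
(2001).

\end{thebibliography}

\end{document}
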